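\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\Omega}
\newcommand{\cW}{\overline\Omega}
\newcommand{\p}{\partial}
\newcommand{\dbar}{\overline\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\z}{\zeta}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\ctr}{\mathbin{\lrcorner}}

\title[Local regularity on convex domains]{On local regularity of the
$\dbar$-Neumann problem on convex domains of infinite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the smoothly bounded convex domains in $\C^2$ on which the
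$\dbar$-Neumann problem is locally regular, and those on which the Bergman
kernel is smooth off the boundary diagonal. Both properties are equivalent to a
logarithmic bound for the width of rectangles near the boundary. This bound is
sufficient in every dimension. In particular, local regularity holds on every
smooth strictly convex domain, however flat.
\end{abstract}
\maketitle

\section{Introduction}

Let $\W\subset\C^n$ be a smoothly bounded pseudoconvex domain, with
$\dbar$-Neumann operators $N_q$, Bergman projection $P$ and Bergman kernel $K$.
An operator $T$ on $L^2(\W)$ is \emph{pseudolocal} if, for every open
$U\subset\C^n$, $Tf$ is smooth on $U\cap\cW$ whenever $f$ is. On domains of
finite type, $N_q$ and $P$ are pseudolocal \cite{KN,Ca2}, and $K$ is smooth on
$\cW\times\cW$ off the boundary diagonal $\Delta=\{(p,p):p\in\p\W\}$
\cite{Ke,Be,Bo}. On convex domains of infinite type, global regularity always
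holds \cite{BS2} and compactness has been characterized \cite{FS}. To our
knowledge, local regularity has been decided only for special classes of such
domains. Here we decide it for all smooth convex domains in $\C^2$. The
condition we find is sufficient in $\C^n$. We do not know whether it is
necessary when $n\ge3$.

\subsection{Convex domains of infinite type}

\begin{problem}
On which smoothly bounded convex domains is the $\dbar$-Neumann operator
pseudolocal? On which of them is $K\in C^\infty(\cW\times\cW\setminus\Delta)$?
\end{problem}

An analytic disc in the boundary is an obstruction \cite{Ca1,DP,Chen}. Kohn
\cite{Ko2} proved that a superlogarithmic estimate is sufficient. Such an
estimate holds when $\alpha<1$ for the two models
\begin{equation}\label{models}
\re z_2+\exp(-1/|z_1|^\alpha)<0,\qquad \re z_2+\exp(-1/|\re z_1|^\alpha)<0,
\end{equation}
see \cite{KZ}. Christ \cite{Ch2} showed that for a class of tubes, including
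the second model, it is also necessary for hypoellipticity of the Kohn
Laplacian. It is not necessary in general, since the first model is locally
regular for every $\alpha$. Results of this last kind use cutoff functions whose
gradients are subelliptic multipliers. They are due to Kohn \cite{Ko1}, and were
extended in \cite{BKZ,BPZ,KR} under hypotheses on the defining function, on the
set of degenerate points, or on the existence of suitable cutoffs.

A similar threshold appears in the work of Forn\ae ss, Lee and Zhang \cite{FLZ} on
supnorm estimates for $\dbar$. They consider Henkin's support function
\[
F(z,\z)=\sum_j\frac{\p\rho}{\p\z_j}(\z)(z_j-\z_j),\qquad \z\in\p\W,
\]
where $\rho$ is a defining function. They bound $|\re F|$ from below by
convexity, and observe that only its logarithm matters. For \eqref{models} this
leads to the condition $\alpha<1$. We show that the size of $\log|\re F|$ also
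governs local regularity, and that for this problem it gives the exact answer.

Normalize $|\nabla\rho|=1$ on $\p\W$. A \emph{cap of height $\delta$} is a set
\[
\{z\in\cW:\ 2|\re F(z,\z)|\le\delta\},\qquad\z\in\p\W .
\]
Let $\omega(\eta,\delta)$ be the supremum of the numbers $s$ such that some cap
of height $\delta$ contains a rectangle with sides $\eta$ and $s$ that lies in a
complex line. Put $\omega=0$ if there is no such rectangle. Our condition is
\begin{equation}\label{L}\tag{L}
\lim_{\delta\to0}\ \omega(\eta,\delta)\log\frac1\delta=0
\qquad\text{for every }\eta>0 .
\end{equation}

We prove the following for smoothly bounded convex domains. In $\C^2$, condition
\eqref{L} is equivalent to pseudolocality of $N_1$, to pseudolocality of $P$,
and to smoothness of $K$ off $\Delta$ (Theorem \ref{main}). In $\C^n$ it implies
all of these, and pseudolocality of every $N_q$. Moreover, with no condition at
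all, singularities can move only inside complex tangent hyperplanes (Theorem
\ref{suff}). The last statement covers domains such as the following.

\begin{example}
Let $g$ be a smooth even function on $\R$ with $g(0)=0$, such that $g''\ge0$
vanishes exactly on a Cantor set $E$ of positive measure. In real coordinates
put $\W=\{g(x_1)+\dots+g(x_{2n})<c\}$, where $c>0$. The points of
$\p\W\cap E^{2n}$ have infinite type. By the coarea formula they have positive
surface measure for suitable $c$. The boundary contains no segment, so $N_q$ and
$P$ are pseudolocal, no matter how flat $g''$ is on $E$.
\end{example}

Several of our tools are known. Bounded weights with large Hessian go back to
Catlin \cite{Ca2}, and weights with self-bounded gradient to \cite{Mc}. Decay of
projections is obtained from weighted estimates in \cite{Ch1,De,BC}. The control
of cutoffs by the Levi form is Kohn's idea \cite{Ko1}. The obstruction in
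Section 4 is an exponential solution along a thin strip, as in \cite{Ch2}, but
we have no translation invariance at our disposal.

Section 2 collects the background. In Section 3 we construct weights from
$\re F$ and prove sufficiency. In Section 4 we prove necessity in $\C^2$, and
return to the second model in \eqref{models}.

\section{Background Results}

\subsection{The $\dbar$-Neumann problem on a convex domain}

From now on $\W\subset\C^n$, $n\ge2$, is a bounded convex domain with $C^\infty$
boundary. After a dilation its diameter is at most $1$. Let $d(z)$ be the
distance to $\p\W$. The signed distance is convex. Composing it with a convex
nondecreasing function, we get a smooth convex function $\rho$ on a neighborhood
of $\cW$ which equals the signed distance near $\p\W$. Put $\nu=\nabla\rho$.
There is $r_0>0$ such that $\cW$ is a union of closed balls of radius $r_0$.

We write $\|\cdot\|$ for the $L^2$ norm, $\|\cdot\|_k$ for the norm of the
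Sobolev space $H^k(\W)$, and $\|f\|_{-k}=\sup\{|(f,g)|:\|g\|_k\le1\}$. For a
real function $\lambda$ and $X\in\C^n$, put
\[
\p\lambda(X)=\sum\lambda_{z_j}X_j,\qquad
H_\lambda(X)=\sum\lambda_{z_j\bar z_k}X_j\overline{X_k}.
\]
For a $(0,q)$-form $v$ and an increasing $(q-1)$-index $I$, let
$v^I=(v_{jI})_j\in\C^n$. Then $H_\lambda(v)=\sum_IH_\lambda(v^I)$, and
$\p\lambda\ctr v$ is the form with coefficients $\p\lambda(v^I)$. Let $P_q$ be
the orthogonal projection onto the $\dbar$-closed $(0,q)$-forms, so that
$P=P_0$. We use the standard identities between $N_q$, $P_q$, $\dbar$ and
$\dbar^*$ (see \cite{St}), and the following three results.

\smallskip
(A) (Boas and Straube \cite{BS1,BS2}.) The operators $N_q$ and $P_q$ are bounded
on $H^k(\W)$ for all $k\ge0$. They are self-adjoint, so they are also bounded
for $\|\cdot\|_{-k}$.

(B) (Morrey, Kohn, H\"ormander \cite{Ho,St}.) If $\varphi\in C^2(\cW)$ is real
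and $v\in\Dom\dbar\cap\Dom\dbar^*$ has degree $q\ge1$, then
\[
\int_\W H_\varphi(v)e^{-\varphi}\le
\int_\W\big(|\dbar v|^2+|\dbar^*v+\p\varphi\ctr v|^2\big)e^{-\varphi}.
\]

(C) (H\"ormander \cite{Ho}, in the form of \cite[Ch.~VIII]{Dem}.) Let $\lambda$
be smooth and strictly plurisubharmonic on a pseudoconvex open set. Let $a$ be a
$\dbar$-closed $(0,1)$-form with $|\sum\overline{a_j}X_j|^2\le\Theta
H_\lambda(X)$ for all $X$, where $\Theta$ is a function with
$\int\Theta e^{-\lambda}<\infty$. Then $\dbar f=a$ has a solution with
$\int|f|^2e^{-\lambda}\le\int\Theta e^{-\lambda}$.

\subsection{Pseudolocal operators and the Bergman kernel}

Let $\chi_1,\chi_2\in C^\infty(\cW)$ be real, with disjoint supports. We say
that $T$ is \emph{smoothing between} $\chi_1$ and $\chi_2$ if $\chi_1T\chi_2$
and $\chi_2T\chi_1$ are bounded from $L^2$ to $H^j$ for every $j$.

\begin{prop}\label{kernel}
An operator $T=N_q$ or $P_q$ is pseudolocal if and only if it is smoothing
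between every such pair. If $P$ or $N_1$ is smoothing between $\chi_1$ and
$\chi_2$, and $\chi_i=1$ near $p_i\in\cW$, then $K$ is smooth up to the boundary
near $(p_1,p_2)$.
\end{prop}

\begin{proof}
In the first assertion, necessity follows from the closed graph theorem. For
sufficiency write $f=\chi f+(1-\chi)f$ with $\chi f$ smooth, and apply (A) to
the first term.

Now let $T$ be smoothing between $\chi_1$ and $\chi_2$. By self-adjointness,
$\|\chi_1T\chi_2f\|\lesssim\|f\|_{-2j}$. Interpolation with the bound from $L^2$
to $H^{2j}$ gives $\|\chi_1T\chi_2f\|_j\lesssim\|f\|_{-j}$ for all $j$. For
$w\in\W$ near $p_2$, choose $\phi_w\in C_c^\infty(\W)$ nonnegative, radial about
$w$, of integral $1$, and supported where $\chi_2=1$. Put
$f=(-1)^{|\beta|}\p_{\bar z}^\beta\phi_w$. Then
\[
\p_{\bar w}^\beta K(\cdot,w)=Pf=f-\dbar^*N_1\dbar f .
\]
By the Sobolev embedding, $\|f\|_{-j}$ and $\|\dbar f\|_{-j}$ are bounded
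uniformly in $w$ for large $j$. Hence all derivatives of $K$ are bounded near
$(p_1,p_2)$.
\end{proof}

\section{Convex domains with thin flat parts}

Let $V_1,V_2\subset\cW$ be disjoint compact sets. Let $s(\delta)$ be the
supremum of the numbers $s\ge0$ for which there are a cap $C$ of height $\delta$
and points $p_i\in C\cap V_i$ with
\[
is(p_1-p_2)\in C-C .
\]
Put $s(\delta)=0$ if no such cap meets both sets. In Lemma \ref{weights} and
Proposition \ref{agmon} we assume that
\begin{equation}\label{thin}
s(\delta)\log(1/\delta)\to0\qquad\text{as }\delta\to0 .
\end{equation}
We will separate $V_1$ from $V_2$ by a weight which is a function of $\nu$ away
from a cap, and a function of one linear form inside it. Convexity controls both
parts.

\begin{lem}\label{gauss}
Each real component $\nu_m$ of $\nu$ satisfies, on $\cW$,
\[
|\p\nu_m(X)|^2\lesssim H_\rho(X),\qquad
|H_{\nu_m}(X)|\lesssim|X|\,H_\rho(X)^{1/2}.
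\]
\end{lem}

\begin{proof}
The real Hessian $D^2\rho$ is bounded and positive semidefinite. If $e_m$ is the
$m$th real basis vector, then
\[
4H_\rho(X)=D^2\rho(X,X)+D^2\rho(iX,iX),\quad
2\p\nu_m(X)=D^2\rho(e_m,X)-iD^2\rho(e_m,iX).
\]
The first inequality follows from Cauchy--Schwarz. For a unit vector $X$, the
function $z\mapsto H_\rho(X)$ is nonnegative near $\cW$ and has bounded second
derivatives. Its gradient is therefore $O(H_\rho(X)^{1/2})$, and the $m$th
component of this gradient is $H_{\nu_m}(X)$.
\end{proof}

\begin{lem}\label{weights}
Fix $M\ge1$ and put $t=M\log(1/\gamma)$. For small $\gamma>0$ and any
$p_i\in V_i$, there are real $\psi,\lambda\in C^\infty(\cW)$ with the following
properties, uniformly in $p_1,p_2$.
\begin{enumerate}
\item $0\le\psi\le t$, $\psi=t$ on $B(p_1,\gamma^5)$, $\psi=0$ on
$B(p_2,\gamma^5)$, and $\|\psi\|_{C^j}\lesssim t\gamma^{-4j}$ for each $j$.
\item $0\le\lambda\le1$, $H_\lambda(X)\gtrsim|X|^2$ and
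$|\p\lambda(X)|^2\le H_\lambda(X)/32$.
\item $|\p\psi(X)|^2+|H_\psi(X)|\le\e(\gamma)H_\lambda(X)$ where $d\le\gamma^4$.
Here $\e(\gamma)\to0$ as $\gamma\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a smooth function $\theta:\R\to[0,1]$ which is $0$ on $(-\infty,1/3]$ and
$1$ on $[2/3,\infty)$. We will take $\lambda=\frac1{400}\sum e^{g_j}$, with at
most four convex functions $g_j\le1$. One of them is $g_0=|z-z_0|^2$, where
$z_0\in\W$ is fixed. Since
\[
H_\lambda=\tfrac1{400}\sum e^{g_j}\big(H_{g_j}+|\p g_j|^2\big),
\]
property (2) then follows from Cauchy--Schwarz.

If $d(p_2)\ge2\gamma^4$, take $\psi=t\theta(|z-p_2|^2/\gamma^8)$. Otherwise, if
$d(p_1)\ge2\gamma^4$, take $\psi=t-t\theta(|z-p_1|^2/\gamma^8)$. In both cases
$\psi$ is constant near $\{d\le\gamma^4\}$, and we use $g_0$ alone.

So assume $d(p_i)<2\gamma^4$ for $i=1,2$. Let $\z$ be the boundary point nearest
to $p_2$, and put
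\[
\ell(z)=-2\re F(z,\z)=\langle\nu(\z),\z-z\rangle\ge0,\qquad
\delta=2\gamma,\qquad C=\cW\cap\{\ell\le\delta\}.
\]
Then $p_2\in C$, and
\begin{equation}\label{incap}
d(z)\le2\gamma^4\ \text{ and }\ |\nu(z)-\nu(\z)|\le\gamma
\quad\text{imply}\quad z\in C.
\end{equation}
Indeed, let $z'$ be the boundary point nearest to $z$. Then $\nu(z')=\nu(z)$ and
$\langle\nu(z'),\z-z'\rangle\le0$. Hence
$\ell(z)\le\langle\nu(\z)-\nu(z'),\z-z'\rangle+2\gamma^4\le2\gamma$.

Put $\theta_1=\theta(|\nu-\nu(\z)|^2/\gamma^2)$ and $\sigma=s(\delta)+\gamma$.
By \eqref{thin}, $t\sigma\to0$. If $|\nu(p_1)-\nu(\z)|\ge\gamma$, put $b=0$ and
$\theta_2=0$. Otherwise $p_1\in C$, so $i\sigma(p_1-p_2)\notin C-C$. There is
then a real linear form $b$ with
\[
|b|\le1\ \text{ on }C-C,\qquad b(i(p_1-p_2))\ge1/\sigma .
\]
As $C$ contains a ball of radius $\gamma$, the norm of $b$ is at most
$1/\gamma$. In this case put
\[
\theta_2(z)=\theta\Big(\frac{b(i(z-p_2))}{b(i(p_1-p_2))}\Big).
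\]
In both cases define $\psi=t\big(1-(1-\theta_1)(1-\theta_2)\big)$. Property (1)
is immediate. Define
\[
g_1=\rho/\gamma^4,\qquad g_2=-\ell/\delta,\qquad g_3=b(z-\z)-\ell/\delta .
\]
On $C$ we have $-2\le g_3\le1$. If $\ell(z)>\delta$, then by convexity
$\z+\delta(z-\z)/\ell(z)\in C$, so $g_3(z)\le0$. Thus all $g_j\le1$ on $\cW$.
Moreover,
\[
H_\lambda\gtrsim\gamma^{-4}H_\rho\ \text{ on }\{d\le\gamma^4\},\qquad
H_\lambda\gtrsim|\p g_2|^2+|\p g_3|^2\gtrsim|\p b|^2\ \text{ on }C .
\]
On $\{d\le\gamma^4\}$, Lemma \ref{gauss} and the chain rule now give
\[
|\p\theta_1|^2+|H_{\theta_1}|\lesssim
\gamma^{-2}H_\rho+\gamma^{-1}|X|H_\rho^{1/2}\lesssim\gamma H_\lambda .
\]
The forms $z\mapsto b(z)$ and $z\mapsto b(iz)$ have complex gradients that
differ by the factor $i$. Hence, on $C$,
\[
|\p\theta_2|^2+|H_{\theta_2}|\lesssim\sigma^2|\p b|^2\lesssim\sigma^2H_\lambda .
\]
By \eqref{incap}, $\psi$ is constant near every point of
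$\{d\le\gamma^4\}\setminus C$. So (3) holds with
$\e(\gamma)=O\big(t^2(\gamma+\sigma^2)\big)$.
\end{proof}

The next estimate has an error term, which is small when $f$ has high frequency.

\begin{prop}\label{agmon}
Let $k\ge M+1$ be an integer and let $T=P_q$ or $N_q$. For small $\gamma$, the
weight of Lemma \ref{weights} satisfies
\[
\|e^\psi Tf\|\lesssim\|e^\psi f\|+\gamma^{-21k}\|f\|_{1-k},\qquad f\in L^2 .
\]
The constant does not depend on $\gamma$, $p_1$, $p_2$ or $f$.
\end{prop}

\begin{proof}
For $v\in\Dom\dbar\cap\Dom\dbar^*$ of positive degree, put
\[
Q=\|e^\psi\dbar v\|+\|e^\psi\dbar^*v\|,\qquad
[v]=Q+\gamma^{-21k}\|v\|_{-k}.
\]
We first prove that, for small $\gamma$,
\begin{equation}\label{basic}
\|e^\psi v\|\lesssim[v],\qquad\|e^\psi\p\psi\ctr v\|\le\tfrac14[v].
\end{equation}
Let $J=\int e^{2\psi}H_\lambda(v)$, so that $\|e^\psi v\|^2\lesssim J$. Choose
$\chi\in C_c^\infty(\W)$ equal to $1$ on $\{d\ge\gamma^4\}$, with
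$0\le\chi\le1$ and $\|\chi\|_{C^j}\lesssim\gamma^{-4j}$. Put
$\tilde v=\chi e^\psi v$. We apply (B) with $\varphi=\lambda-2\psi$. We have
\[
|\dbar^*v+\p\varphi\ctr v|^2\le
3|\dbar^*v|^2+3|\p\lambda\ctr v|^2+12|\p\psi\ctr v|^2 .
\]
The terms with $\p\lambda$ are absorbed by (2) of Lemma \ref{weights}. Those
with $\p\psi$ and $H_\psi$ are absorbed by (3) where $d\le\gamma^4$, and are
$O(\gamma^{-9}|v|^2)$ elsewhere. Therefore
\begin{equation}\label{J}
J\lesssim Q^2+\gamma^{-9}\|\tilde v\|^2,\qquad
\|e^\psi\p\psi\ctr v\|^2\lesssim\e(\gamma)J+\gamma^{-9}\|\tilde v\|^2 .
\end{equation}
Since $\tilde v$ has compact support,
\[
\|\nabla\tilde v\|\lesssim\|\dbar\tilde v\|+\|\dbar^*\tilde v\|
\lesssim Q+\gamma^{-5}J^{1/2},\qquad
\|\tilde v\|_{H^{-k}(\C^n)}\lesssim\gamma^{-M-5k}\|v\|_{-k}.
\]
Splitting the Fourier transform of $\tilde v$ at frequency $\gamma^{-10}$, we
obtain
\[
\gamma^{-9}\|\tilde v\|^2\lesssim
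\gamma^{11}Q^2+\gamma J+\gamma^{-9-2M-30k}\|v\|_{-k}^2
\lesssim\gamma\big(J+[v]^2\big).
\]
Together with \eqref{J} this proves \eqref{basic}.

Now let $f$ have degree $q$. Put $g=P_qf$ and
$\mathcal E=\gamma^{-21k}\|f\|_{1-k}$. Let $v=(\dbar^*N_{q+1})^*f$, with $v=0$
if $q=n$. Then $\dbar v=0$ and $\dbar^*v=f-g$. By (A) and duality,
$\|v\|_{-k}\lesssim\|f\|_{1-k}$. Put $a_1=\|e^\psi(f-g)\|$ and
$a_2=\|e^\psi g\|$. By \eqref{basic},
\[
|(e^\psi(f-g),e^\psi g)|=|(v,\dbar(e^{2\psi}g))|
=2|(e^\psi\p\psi\ctr v,e^\psi g)|\le\tfrac12\big(a_1+O(\mathcal E)\big)a_2 .
\]
Thus $\|e^\psi f\|^2\ge a_1^2+a_2^2-(a_1+O(\mathcal E))a_2$. It follows that
\[
a_1+a_2+\|e^\psi v\|\lesssim\|e^\psi f\|+\mathcal E ,
\]
which proves the result for $P_q$.

For $q\ge1$ put $v'=N_qg$ and $h=\dbar^*v'=\dbar^*N_qf$. Then $\dbar v'=0$,
$\dbar h=g$, and $[v']\le\|e^\psi h\|+O(\mathcal E)$. By \eqref{basic},
\[
\|e^\psi h\|^2=(v',\dbar(e^{2\psi}h))
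\le O\big([v']a_2\big)+\tfrac12[v']\,\|e^\psi h\| .
\]
Hence $\|e^\psi h\|\lesssim a_2+\mathcal E$. Finally $\dbar N_qf=v$ and
$\dbar^*N_qf=h$, so \eqref{basic} applied to $N_qf$ gives the result for $N_q$.
\end{proof}

\begin{thm}\label{suff}
Let $\W\subset\C^n$ be a smoothly bounded convex domain, and let $T$ be any of
the operators $N_q$, $P_q$.
\begin{enumerate}
\item If \eqref{L} holds, then $T$ is pseudolocal and
$K\in C^\infty(\cW\times\cW\setminus\Delta)$.
\item Let $p\in\p\W$ and $Z_p=\{z\in\cW:F(z,p)=0\}$. If $f\in L^2$ is smooth
near $Z_p$, then $Tf$ is smooth near $p$. Also, $K$ is smooth near $(p,p')$ for
every $p'\in\cW\setminus Z_p$.
\end{enumerate}
In particular, the conclusions of (1) hold if $Z_p=\{p\}$ for all $p$. This is
the case when $\p\W$ contains no line segment.
\end{thm}

\begin{proof}
We claim that under \eqref{thin}, $T$ is smoothing between any $\chi_1,\chi_2$
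supported in $V_1,V_2$. As \eqref{thin} is symmetric, it suffices to treat
$\chi_1T\chi_2$.

Fix $j\ge1$. Put $M=20n+60(j+1)$ and $k=M+1$. Let $\Lambda\ge1$ be the
self-adjoint operator on $L^2$ with domain $H^M$ and $\|\Lambda f\|=\|f\|_M$.
Then $\|\Lambda^{-1}f\|=\|f\|_{-M}$. Given $f$ with $\|f\|=1$, write
$f=\sum f_\tau$ over $\tau=1,2,4,\dots$, where $f_\tau$ is the spectral
component of $f$ in $[\tau^M,(2\tau)^M)$. Then
\[
\|f_\tau\|\le1,\qquad\|f_\tau\|_M\lesssim\tau^M,\qquad
\|f_\tau\|_{-M}\le\tau^{-M}.
\]
For large $\tau$ put $\gamma=\tau^{-1/30}$. Cover $V_1$ and $V_2$ by
$O(\gamma^{-10n})$ balls of radius $\gamma^5$ centered in these sets. Write
$\chi_2$ as a sum of bounded functions $\chi$, each supported in one ball
$B(p_2,\gamma^5)$, with $\|\chi\|_{C^M}\lesssim\gamma^{-5M}$. Then
$\|\chi f_\tau\|_{-M}\lesssim\gamma^{25M}\le\gamma^{21k}$. Proposition
\ref{agmon} shows that the $L^2$ norm of $T(\chi f_\tau)$ on each ball
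$B(p_1,\gamma^5)$ is $O(\gamma^M)$. Summing over all pairs of balls,
\[
\|\chi_1T\chi_2f_\tau\|\lesssim\gamma^{M-20n}=\tau^{-2j-2}.
\]
By (A) we also have $\|\chi_1T\chi_2f_\tau\|_M\lesssim\tau^M$, for every $\tau$.
Since $M\ge2j$, the interpolation inequality gives
$\|\chi_1T\chi_2f_\tau\|_j\lesssim\tau^{-1}$. Summation over $\tau$ proves the
claim.

To prove (1), let $p_i\in C\cap V_i$ and $is(p_1-p_2)=a-a'$ with $a,a'\in C$.
The midpoints between points of $[p_2,p_1]$ and points of $[a',a]$ fill a
rectangle in $C$. It lies in a complex line and has sides $|p_1-p_2|/2$ and
$s|p_1-p_2|/2$. Hence $s(\delta)\le\omega(\eta,\delta)/\eta$, where $2\eta$ is
the distance between $V_1$ and $V_2$. So \eqref{L} gives \eqref{thin} for all
$V_1,V_2$, and Proposition \ref{kernel} applies.

To prove (2), let $V_2$ be a compact set disjoint from $Z_p$. Choose a compact
neighborhood $V_1$ of $p$ in $\cW$, disjoint from $V_2$, such that
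$F(p_2,p_1)\ne0$ for $p_1\in V_1\cap\p\W$ and $p_2\in V_2$. Suppose that $p_1$,
$p_2$, $s$ are as in the definition of $s(\delta)$, for the cap at $\z$. Then
\[
|F(p_1,\z)-F(p_2,\z)|\le\delta+\delta/s .
\]
If $s/\delta\to\infty$ along a sequence $\delta\to0$, we may pass to limit
points $p_1,p_2,\z$. The point $p_1$ lies on the tangent plane at $\z$, so
$p_1\in\p\W$ and $\nu(p_1)=\nu(\z)$. Then $F(p_2,p_1)=F(p_2,\z)-F(p_1,\z)=0$,
which is impossible. Thus $s(\delta)=O(\delta)$ and \eqref{thin} holds. Now write
$f=\chi f+(1-\chi)f$, with $\chi=1$ near $Z_p$ and $\chi f$ smooth. Apply (A) to
the first term and the claim to the second. The statement on $K$ follows from
Proposition \ref{kernel}.
\end{proof}

\section{Flat strips in convex domains in $\C^2$}

\begin{thm}\label{main}
For a smoothly bounded convex domain $\W\subset\C^2$ the following are
equivalent.
\begin{enumerate}
\item[(a)] $N_1$ is pseudolocal.
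\item[(b)] $P$ is pseudolocal.
\item[(c)] $K\in C^\infty(\cW\times\cW\setminus\Delta)$.
\item[(d)] Condition \eqref{L} holds.
\end{enumerate}
\end{thm}

By Theorem \ref{suff}, (d) implies (a) and (b). By Proposition \ref{kernel},
each of these implies (c). We therefore assume that (c) holds and that \eqref{L}
fails for some $\eta$, and we derive a contradiction.

The idea is as follows. At suitable scales $\W$ is close to the product of the
strip $\{|\im u|<1\}$ with a half-plane. On this strip, $e^{\pi u/2}$ is
orthogonal to all rapidly decreasing holomorphic functions. We show that (c)
forces a derivative of the Bergman kernel to decrease faster than
$e^{-\pi|u|/2}$, and this contradicts its reproducing property.

We first note that $\p\W$ contains no closed affine complex disc. Suppose that
$D$ is such a disc, with center $a$. For $z_0\in\W$ the discs $(1-t)D+tz_0$,
$0<t<1$, lie in $\W$. Call their centers $a_t$. The maximum principle and (c)
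show that $K(a_t,a_t)$ is bounded as $t\to0$. This is impossible, because
$(-F(\cdot,a))^{-1/2}$ is square integrable and tends to infinity at $a$.

Let $0<\e\le1/100$ be a small absolute constant, to be chosen at the end. For
$0<r<1$ put $U_r=\{w\in\C:|w-i|<r|w+i|\}$.

\begin{lem}\label{scales}
There is a sequence $\delta\to0$ with the following property. For each $\delta$
there are unitary affine coordinates $(z_1,z_2)$ and a number $\mu>0$, with
$\mu\to0$, such that in the notation
\[
A=\delta^{-\e/2},\quad u=x+iy=\frac{z_1}\mu,\quad w=\frac{z_2}{\delta A},\quad
L=\frac{\e\eta}{16\mu},\quad r=1-A^{-1/2}
\]
we have:
\begin{enumerate}
\item $|z|\le2$ and $|u|\le1/\mu\le C_1\log A$ on $\W$, with $C_1$ independent
of $\delta$;
\item $\im w>0$ on $\W$, and $|y|\le1+9\e$ on $\W\cap\{|w|\le A\}$;
\item $\W$ contains $\Pi=\{|x|\le L,\ |y|\le1\}\times U_r$.
\end{enumerate}
\end{lem}

\begin{proof}
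There are $c>0$ and caps of heights $\delta_*\to0$ which contain rectangles, in
complex lines, with sides $\eta$ and $s=c/\log(1/\delta_*)$. Choose coordinates
so that $\W\subset\{\im z_2>0\}$, the cap is $\cW\cap\{\im z_2\le\delta_*\}$,
and $\re z_2=0$ at the center of the rectangle. Let $(e_1,e_2)$ be the unit
direction of its long side. Then $|\im e_2|\le\delta_*/\eta$ and
$|\re e_2|\le\delta_*/s$. For small $\delta_*$ it follows that $|e_1|\ge1/2$,
and that $|z_2|\le\delta_0:=\sqrt{\delta_*}$ on the rectangle.

For $\delta\ge\delta_0$, let $D(\delta)$ be the projection of
$\cW\cap\{|z_2|\le\delta\}$ to the $z_1$-plane, and let $2a(\delta)$ be its
minimal width. The convex set $D(\delta)$ has diameter at least $\eta/2$, and
$a(\delta_0)\ge c'/\log(1/\delta_0)$ with $c'=c/8$. The set
$D(\delta)-D(\delta)$ contains the closed disc of radius $2a(\delta)$ about $0$.
So $D(\delta)$ has a chord of length $2a(\delta)$ in every direction, and it
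contains a square of side $a(\delta)$. Since $\p\W$ contains no disc,
compactness shows that $a(\delta)\to0$ as $\delta\to0$, uniformly in the choice
of coordinates.

Put $\delta_{j+1}=\delta_j^{1-\e}$ and $l_j=\log(1/\delta_j)$. As $a\le1$, there
is a first $j$ with $a(\delta_{j+1})\le(1-\e)^{-2}a(\delta_j)$. For this $j$,
\[
1\ge a(\delta_j)\ge(1-\e)^{-2j}c'/l_0=c'l_0/l_j^2\ge c'/l_j .
\]
In particular $l_j\to\infty$ as $\delta_*\to0$. Take $\delta=\delta_j$, and put
$a=a(\delta)$ and $a'=a(\delta^{1-\e})$. Then $a\le a'\le(1+3\e)a$ and $a'\to0$.

Rotate and translate $z_1$ so that $D(\delta^{1-\e})\subset\{|\im z_1|\le a'\}$.
A vertical chord of $D(\delta)$ of length $2a$ covers the range
$|\im z_1|\le(1-6\e)a'$. For small $\delta$, some point of $D(\delta)$ has
horizontal distance at least $\eta/8$ from this chord. The convex hull of the
chord and the point contains, after a real translation, the rectangle
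\[
|\re z_1|\le\e\eta/16,\qquad|\im z_1|\le\mu:=(1-8\e)a' .
\]
This gives (1) and (2), because $\delta A^2=\delta^{1-\e}$.

For (3), let $z_1\in D(\delta)$, and choose $(z_1,t_0)\in\cW$ with
$|t_0|\le\delta$. This point lies in a closed ball in $\cW$ of radius $r_0$, with
center $(c_1,c_2)$. Since $\im c_2\ge r_0$, we have
$\im(c_2-t_0)\ge r_0-\delta$ and $|\re(c_2-t_0)|\le\sqrt{2r_0\delta}$. Hence
$(z_1,t_0+t)$ lies in the open ball whenever
\[
|t|^2+2\sqrt{2r_0\delta}\,|t|<2(r_0-\delta)\im t .
\]
On $U_r$ we have $\im w\ge A^{-1/2}/2$ and $|w|\le2A^{1/2}$. So $t=\delta Aw-t_0$
satisfies $\im t\ge\delta(A^{1/2}/2-1)$ and $|t|\le3\delta A^{3/2}$. The
inequality therefore holds for small $\delta$.
\end{proof}

From now on, norms and inner products refer to Lebesgue measure in $(u,w)$. This
does not change $P$. The symbol $\lesssim$ will have absolute constants. The
symbols $O(\cdot)$ and $o(1)$ refer to $\delta\to0$, and may depend on $\e$ and
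on the choices made below. Put
\[
R=\e^{-1/2},\qquad\kappa=\e^{1/4}.
\]
Choose an integer $m\ge(R+4)C_1+1$, and $\eta'>0$ with $\eta'\le\e\eta/64$ and
$(R+4)C_1\eta'\le1/64$.

Let $\mathbb H$ be the upper half-plane, and let $\Gamma(w)$ be a multiple of
$(w+i)^{-m-2}$ with norm $1$ in $L^2(\mathbb H)$. It is the derivative
$\p_{\bar w}^m$ of a multiple of $(\im w)^m\Gamma$, and the latter belongs to the
Sobolev space $H_0^m(\mathbb H)$. So there is $\phi_2\in C_c^\infty(\mathbb H)$
with $\|\p_{\bar w}^m\phi_2-\Gamma\|\le1/2$. Fix a radial function
$\phi_1\in C_c^\infty(\{|u|<1/2\})$ with integral $1$. Define
\[
f=\phi_1(u)\,\p_{\bar w}^m\phi_2(w),\qquad h=Pf,\qquad
Z=\W\cap\{|u|\le\eta'/\mu,\ w\in U_{r^2}\}.
\]
For small $\delta$, $f$ is supported in $\Pi$, and $\|h\|\le\|f\|\lesssim1$.
Since $\eta'/\mu\le L/4$, Lemma \ref{scales} gives
\begin{equation}\label{edge}
Z\setminus\Pi\subset\{1<|y|\le1+9\e\}.
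\end{equation}

\begin{lem}\label{tail}
We have $\|e^{(R+4)|u|}h\|_{L^2(\W\setminus Z)}=O(A^{-1/64})$.
\end{lem}

\begin{proof}
On $\{|u|>\eta'/\mu\}$ the Euclidean distance to the support of $f$ is at least
$\eta'/2$. Integrate by parts $m$ times in the formula for $Pf$, and use (c).
This gives $|h|=O(\mu^2(\delta A)^{m+2})$ there. The volume of $\W$ in the
coordinates $(u,w)$ is $O((\mu\delta A)^{-2})$, so the norm of $h$ on this set
is $O(A^{-m})$. Also $e^{(R+4)|u|}\le A^{m-1}$ on $\W$.

On $\{|u|\le\eta'/\mu\}$ we have $e^{(R+4)|u|}\le A^{1/64}$. It therefore
suffices to show that the norm of $h$ on $\W\cap\{w\notin U_{r^2}\}$ is
$O(A^{-1/32})$. If $w\in\mathbb H\setminus U_{r^2}$, then
$4\im w\le(1-r^4)|w+i|^2$. Hence $|w|>A^{1/8}$ or $\im w\le4A^{-1/4}$.

For the first alternative we use the support function $-iw$, which has positive
real part on $\W$. The function $(-iw)^{1/2}h$ is holomorphic and square
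integrable, so
\[
2^{-1/2}\int_\W|w|^{1/2}|h|^2\le\re\big(h,(-iw)^{1/2}h\big)
=\re\big(f,(-iw)^{1/2}h\big)=O(1).
\]
Thus the integral of $|h|^2$ over $\{|w|>A^{1/8}\}$ is $O(A^{-1/16})$.

In the second alternative $d\le\im z_2\le4\delta A^{3/4}$. In the original
coordinates, (A) gives $\|h\|_1=O((\delta A)^{-1})\|f\|$, and the trace
inequality gives $\int_{d\le t}|h|^2=O(t)\|h\|\,\|h\|_1$. So the integral of
$|h|^2$ over this set is $O(A^{-1/4})\|f\|^2$, in either system of coordinates.
\end{proof}

\begin{lem}\label{decay}
If $\e$ is smaller than an absolute constant, then
$\|e^{3\pi|x|/4}h\|\lesssim1$ for small $\delta$.
\end{lem}

\begin{proof}
Let $\beta=\pm3\pi/4$, $g=e^{\beta u}h$ and $\sigma=e^{-2i\beta y}$. We must
bound $\|g\|$. Since $\sigma g=e^{\beta\bar u}h$, every square integrable
holomorphic function $\varphi$ on $\W$ satisfies
\begin{equation}\label{orth}
(\sigma g,\varphi)=(e^{\beta\bar u}f,\varphi).
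\end{equation}
In particular $\|P(\sigma g)\|\lesssim1$. Put $Z_0=Z\cap\{|y|\le1-\kappa\}$.

\smallskip
\emph{Step 1. We show that}
\begin{equation}\label{step1}
\|g\|\lesssim1+\|g\|_{L^2(Z_0)}+\kappa^{1/2}\|g\|+o(1).
\end{equation}
Choose a smooth convex function $\Phi$ on $\R$ with $0\le\Phi(y)\le C_2(1+|y|)$,
where $C_2$ is absolute, such that $\Phi''\ge1$ for $|y|\le2$ and
$\Phi''\ge1/\kappa$ for $1-\kappa\le|y|\le1+\kappa$. Put
\[
\lambda=e^{\Phi(y)}\,|1-iwA^{-3/4}|^{-4C_1C_2}+|z|^2 .
\]
Then $0\le\lambda\lesssim1$ on $\W$. For $|w|\le A$ this follows from Lemma
\ref{scales}(2). For $|w|>A$ it follows from Lemma \ref{scales}(1) and
$|1-iwA^{-3/4}|\ge A^{1/4}$.

The first term of $\lambda$ is the exponential of the sum of $\Phi(y)$ and a
pluriharmonic function. On $Z$ it is at least $1/2$ for small $\delta$, as
$|w|\le2A^{1/2}$ there. Let $X_u$ be the $u$-component of a vector $X$. Then
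$H_\lambda(X)\ge\Phi''(y)|X_u|^2/8$ on $Z$, and $H_\lambda(X)\ge\mu^2|X_u|^2$
everywhere. Since $\dbar(\sigma g)=\beta\sigma g\,d\bar u$, (C) gives
\[
\|(I-P)(\sigma g)\|^2\lesssim
\int_Z\frac{|g|^2}{\Phi''(y)}+\mu^{-2}\int_{\W\setminus Z}|g|^2 .
\]
The last term is $o(1)$, by Lemma \ref{tail} and $1/\mu\le C_1\log A$. On
$Z\setminus Z_0$ we have $\Phi''\ge1/\kappa$, because $9\e\le\kappa$. This proves
\eqref{step1}.

\smallskip
\emph{Step 2. We show that}
\begin{equation}\label{step2}
\|g\|_{L^2(Z_0)}\lesssim1+(\e^{1/4}+e^{-\kappa R})\|g\|+o(1).
\end{equation}
Let $e_j(w)$, $j\ge0$, be the orthonormal basis of the Bergman space of
$\mathbb H$ that corresponds to the monomials under $w\mapsto(w-i)/(w+i)$. These
functions are orthogonal on $U_r$, with squared norms $r^{2j+2}$. On $\Pi$ write
$g=\sum g_j(u)e_j(w)$. Define the $\ell^2$-valued function
$G=(r^{2j+2}g_j)_j$, which is holomorphic on the rectangle $|x|<L$, $|y|<1$. For
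$b\in\ell^2$ we have
\begin{equation}\label{G}
|G(u)|^2=\int_{U_{r^2}}|g(u,\cdot)|^2,\qquad
\langle G(u),b\rangle=\int_{U_r}g(u,\cdot)\,\overline{\textstyle\sum b_je_j}.
\end{equation}
Extend $G$ by zero to the strip $\Sigma=\{|y|<1\}$. Let $\chi(x)$ be a cutoff
supported in $|x|<L$, equal to $1$ for $|x|\le L/2$, with $|\chi'|\le1$. By
Lemma \ref{tail}, $(1-\chi)G$ and $\dbar(\chi G)$ are $o(1)$ in $L^2(\Sigma)$.
Apply (C) on $\Sigma$ to each component, with weight $y^2$. We obtain a
holomorphic $G_0$ on $\Sigma$ with $\|G_0-G\|_{L^2(\Sigma)}=o(1)$.

By the Paley--Wiener theorem, $G_0(u)=\int e^{i\xi u}\hat G(\xi)\,d\xi$. Put
\[
W_\beta(\xi)=\int_{-1}^1e^{-2(\xi+i\beta)y}\,dy
=\frac{\sinh(2\xi+2i\beta)}{\xi+i\beta},\qquad W_0(\xi)=\frac{\sinh2\xi}\xi .
\]
Then $\|G_0\|_{L^2(\Sigma)}^2=2\pi\int|\hat G|^2W_0$. For our choice of $\beta$
we have $|\sinh(2\xi+2i\beta)|=\cosh2\xi$, and so $|W_\beta|\gtrsim W_0$. Define
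\[
Y^2=2\pi\int_{|\xi|\le R}|\hat G|^2W_0,\qquad
b(u)=\int_{|\xi|\le R}e^{i\xi u}\,\hat G\,\frac{W_\beta}{|W_\beta|}\,d\xi .
\]
The function $b$ is entire, and $\|b\|_{L^2(\Sigma)}=Y$. By Plancherel's theorem,
\begin{gather}
\int_\Sigma\sigma\langle G_0,b\rangle
=2\pi\int_{|\xi|\le R}|\hat G|^2|W_\beta|\gtrsim Y^2,\label{low}\\
\int_\R|b(x+iy)|^2dx\lesssim R\,e^{2R\max(|y|-1,0)}\,Y^2 .\label{growth}
\end{gather}
We use \eqref{orth} with $\varphi=\sum b_j(u)e_j(w)$, noting that
$\int_{\mathbb H}|\varphi(u,\cdot)|^2=|b(u)|^2$. The right side of \eqref{orth}
is $\lesssim Y$ in modulus. We split the left side into three parts.
\begin{itemize}
\item By \eqref{G}, the integral over $\Pi$ is
$\int_\Sigma\sigma\langle G_0,b\rangle+o(1)Y$.
\item By \eqref{edge} and \eqref{growth}, the integral over $Z\setminus\Pi$ has
modulus $\lesssim(\e R)^{1/2}\|g\|Y=\e^{1/4}\|g\|Y$.
\item By \eqref{growth}, $\|e^{-(R+1)|u|}\varphi\|=O(1)Y$. So the integral over
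$\W\setminus(Z\cup\Pi)$ is $o(1)Y$, by Lemma \ref{tail}.
\end{itemize}
Comparison with \eqref{low} gives $Y\lesssim1+\e^{1/4}\|g\|+o(1)$. For
$|\xi|>R$ we have
\[
\int_{|y|\le1-\kappa}e^{-2\xi y}\,dy\le e^{-2\kappa R}\,W_0(\xi).
\]
Hence the norm of $G_0$ on $\{|y|\le1-\kappa\}$ is at most
$Y+e^{-\kappa R}(\|g\|+o(1))$. By \eqref{G} this proves \eqref{step2}.

\smallskip
Since $\kappa R=\e^{-1/4}$, all coefficients of $\|g\|$ on the right of
\eqref{step1} and \eqref{step2} tend to $0$ with $\e$. The norm $\|g\|$ is
finite, so these terms can be absorbed. Thus $\|g\|\lesssim1$ for both signs of
$\beta$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $\varphi=e^{\pi u/2}\Gamma(w)$. By the mean value property and the choice of
$\phi_2$,
\begin{equation}\label{big}
\re(h,\varphi)=\re(f,\varphi)
=\re\int_{\mathbb H}\p_{\bar w}^m\phi_2\ \overline\Gamma\ge\tfrac12 .
\end{equation}
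We split $(h,\varphi)$ as before. The integral over $\W\setminus(Z\cup\Pi)$ is
$o(1)$, by Lemma \ref{tail}. By \eqref{edge} and Lemma \ref{decay}, the integral
over $Z\setminus\Pi$ has modulus
\[
\lesssim\Big(\int_{1<|y|\le1+9\e}e^{\pi x-3\pi|x|/2}\,dx\,dy\Big)^{1/2}
\lesssim\e^{1/2}.
\]
For the integral over $\Pi$, put
$\Psi(u)=e^{\pi u/2}\int_{U_r}h(u,\cdot)\overline\Gamma$, which is holomorphic.
With the cutoff $\chi$ used above, put $J(y)=\int\chi(x)\Psi(x+iy)\,dx$. By Lemma
\ref{tail}, the integral over $\Pi$ is
\[
\int_{-1}^1e^{-i\pi y}J(y)\,dy+o(1).
\]
The Cauchy--Riemann equation gives $J'(y)=-i\int\chi'(x)\Psi(x+iy)\,dx$. By Lemma
\ref{tail} again, $\int_{-1}^1|J'|=o(1)$. Since $\int_{-1}^1e^{-i\pi y}dy=0$, the
integral over $\Pi$ is $o(1)$.

Altogether $|(h,\varphi)|\lesssim\e^{1/2}+o(1)$, with an absolute constant. If
$\e$ was chosen small enough, this contradicts \eqref{big} as $\delta\to0$.
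\end{proof}

We close with a bounded domain built from the second model in \eqref{models}.

\begin{example}
Let $g$ be a smooth even function with $g''>0$ off the origin and
$g(x)=\exp(-1/|x|^\alpha)$ near it. Let $\chi\ge0$ be smooth and convex,
vanishing exactly on $[-1,1]$. Put
\[
\W=\{g(\re z_1)+\chi(\im z_1)+|z_2|^2<1\}.
\]
For $0<\eta\le2$, the width $\omega(\eta,\delta)$ is comparable to
$(\log(1/\delta))^{-1/\alpha}$. The lower bound comes from the rectangle
$\{g(\re z_1)\le\delta,\ |\im z_1|\le1,\ z_2=1-\delta\}$.

For the upper bound, consider a rectangle in a cap of height $\delta$ whose side
of length $\eta$ has unit direction $(e_1,e_2)$. Along both axes of the
rectangle, the second difference of each convex term in the defining function is
$O(\delta)$. The side of length $\eta$ forces $e_2\to0$ and $\re e_1\to0$ as
$\delta\to0$. The other side, of length $s$, then changes $\re z_1$ by at least
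$s/2$. Every second difference of $g$ with small step $t$ is at least a constant
times $\exp(-(2/t)^\alpha)$, and the upper bound follows.

By Theorem \ref{main}, the $\dbar$-Neumann problem on $\W$ is locally regular,
and $K$ is smooth off $\Delta$, exactly when $\alpha<1$.
\end{example}

\end{document}
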